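\documentclass[11pt,letterpaper]{amsart}
\usepackage[english]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\inj}{inj}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title[Branch points of geodesic nets]{Exponential upper and lower bounds for the number of branch points of geodesic nets in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $M$ is a closed $n$-dimensional Riemannian manifold with sectional curvature in $[-1,1]$, then a closed geodesic net of length $l$ in $M$ has at most $n^6\,10^{240\,l/\rho}$ branch points, where $\rho=\min\{1,\inj(M)\}$. This answers a question of S.~Becker-Kahn in every dimension. We also prove that a geodesic net in $\R^n$ with $N$ unbalanced vertices, all of degree $1$, has at most $10^{15N}$ branch points. Both bounds are optimal up to the constant in the exponent. In particular, there are nets in the plane with $6m$ unbalanced vertices of degree $1$ and at least $2^m-m-1$ branch points.
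\end{abstract}

\maketitle

\section{Introduction}

Geodesic nets are graphs in a Riemannian manifold that are stationary for the length functional. They describe the local structure of stationary integral $1$-varifolds \cite{AA}; a survey can be found in \cite{NP}. This paper is about how many vertices a net can have when its length, or the size of its boundary, is bounded.

\begin{definition}
A \emph{geodesic net} in a Riemannian manifold $M$ is a finite embedded graph $\Gamma\subset M$ without isolated vertices, whose edges $e$ are geodesic segments with positive integer weights $w(e)$. Write $T_{ev}$ for the unit tangent vector of $e$ at its endpoint $v$, pointing into $e$, and put
\[
I(v)=\sum_{e\ni v}w(e)T_{ev},\qquad \deg v=\sum_{e\ni v}w(e).
\]
A vertex is \emph{balanced} if $I(v)=0$, and \emph{unbalanced} otherwise. The net is \emph{closed} if all its vertices are balanced. Lengths are always counted with weights.
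\end{definition}

\begin{definition}
A \emph{branch point} is a balanced vertex incident to at least three edges. The \emph{boundary weight} of a net is the sum of the degrees of its unbalanced vertices. Its \emph{imbalance} is $\sum_v|I(v)|$.
\end{definition}

Thus a net with $N$ unbalanced vertices of degree $1$ has boundary weight $N$. Our first result concerns Euclidean spaces.

\begin{theorem}\label{t:eucl}
For every $n$, a geodesic net in $\R^n$ of boundary weight at most $N$ has at most $10^{15N}$ branch points.
\end{theorem}

The problem goes back to Gromov. Memarian \cite{M} found the exact maximum, which is quadratic in $N$, for plane nets with unit weights whose balanced vertices all have degree $3$, or all have degree $4$. The first general bound for $n=2$ was $(25N)^{2N^2}$, proved by Frolov, Gorodkov, Korshunov and Nabutovsky \cite{FGKN}. Theorem~\ref{t:eucl} improves it for all $N\ge4$. Bosch \cite{B} treated nets in $\R^n$ that are sufficiently close to a line of multiplicity $k$, with a bound of the form $k^{O(k^2)}$ for fixed $n$. To our knowledge, no bound for arbitrary nets was known when $n\ge3$.

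\begin{corollary}\label{c:imb}
A geodesic net in $\R^n$ with $U$ unbalanced vertices and imbalance $I$ has at most $10^{15(I+2U)}$ branch points.
\end{corollary}

Becker-Kahn asked whether, on every closed Riemannian manifold, the number of branch points of a closed net is bounded by a function of its length (see \cite[Section 2]{NP}). This was proved for surfaces in \cite{FGKN}. We prove it in all dimensions.

\begin{theorem}\label{t:riem}
Let $M$ be a closed $n$-dimensional Riemannian manifold with sectional curvature in $[-1,1]$, and let $\rho=\min\{1,\inj(M)\}$. Every closed geodesic net of length $l$ in $M$ has at most
\[
n^6\,10^{240\,l/\rho}
\]
branch points. For a net of length $l$ that is not closed, the same bound holds for the number of branch points at distance at least $\rho$ from all unbalanced vertices.
\end{theorem}

\begin{corollary}\label{c:surf}
If $M$ is a closed surface of diameter $d$ and area $v$ with curvature in $[-1,1]$, then a closed geodesic net of length $l$ in $M$ has at most $64\cdot10^{240\,l\max\{1,\,2e^d/v\}}$ branch points.
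\end{corollary}

The corresponding bound in \cite{FGKN} is $(400\bar l)^{(180\bar l)^4}$, where $\bar l=\max\{l,\,e^d/\min\{1,v/4\}\}$.

The next two theorems show that exponential growth does occur.

\begin{theorem}\label{t:plane}
For every $m\ge1$ there is a geodesic net in $\R^2$ with $6m$ unbalanced vertices, all of degree $1$, and at least $2^m-m-1$ branch points. All its edges have weight $1$, and all its vertices have degree at most $6$.
\end{theorem}

\begin{theorem}\label{t:torus}
There is a smooth metric on the $2$-torus which, for every $m\ge1$, has a closed geodesic net of length at most $30m$ with at least $2^m-m-1$ branch points. This metric can be chosen arbitrarily $C^\infty$-close to a fixed flat metric.
\end{theorem}

\par\noindent
{\bf Remarks.} 1. By Theorems \ref{t:eucl} and \ref{t:plane}, the largest number of branch points of a net of boundary weight at most $N$ in $\R^n$ is $e^{\Theta(N)}$, uniformly in $n\ge2$. Memarian \cite[Section 4]{M} mentioned, as a first guess, that nets of bounded degree have no more vertices than trivalent ones. Theorem~\ref{t:plane} shows that this fails for the degree bound $6$.

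\par\noindent
2. Every closed manifold of dimension $n\ge3$ contains a copy of $T^2\times D^{n-2}$. Extending a product metric from this copy, we see that the manifold has a metric with the property in the first sentence of Theorem~\ref{t:torus}. So the dependence on $l$ in Theorem~\ref{t:riem} is of the right order in every dimension.

\par\noindent
3. Theorem~\ref{t:riem} also proves the local form of Becker-Kahn's question, stated as Conjecture~2 in \cite{B}: if $U\Subset V$ are open subsets of any Riemannian manifold, then the number of branch points in $U$ of a net balanced in $V$ is bounded in terms of $U$, $V$, the metric, and the length of the net in $V$. Indeed, embed a compact neighborhood of $\overline U$ in $V$ isometrically in a closed manifold, cut the net near the boundary of this neighborhood, and rescale.

\par\noindent
4. We do not find the best base of the exponential, and we do not decide whether the growth is exponential on a prescribed manifold such as the round sphere.

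\section{Main ideas and plan of the paper}

\subsection{Nets with almost parallel edges}
Suppose that all edges of a net point in almost the same direction. Taking this direction as time, we can view the net as the world lines of $k$ particles whose collisions preserve the sum of the unit tangent vectors. We call such a system a \emph{bundle}. This point of view is used by Bosch \cite{B} in $\R^n$. If the particles form several groups that do not meet during some time interval, then each group is a smaller bundle, and induction on $k$ applies. Splittings of this kind are familiar from hard ball systems, where they lead to bounds of the form $k^{O(k)}$ \cite{BD,Bu}.

We add two things. First, we look at the bundle from a point placed slightly behind its narrowest section. By convexity of the distance function, the total distance that a particle travels on the sphere of directions is at most an absolute constant times the least angular spread of the bundle (section \ref{s:modulo}). This argument uses only Hessian comparison, so it works in any dimension and with curvature.

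Second, among $k$ points of spread $1$ one can always, for some $j\ge1$, cut at least $j$ points off the largest cluster at a scale of order $2^{-j}$. Such a splitting lasts for a time of order $2^{-j}$, but it gains a factor of about $A^j$ in an inductive bound $A^k$. For a large constant $A$ the induction therefore closes.

\subsection{Reduction to almost parallel edges}
In \cite{FGKN} the area of a dual complex is used to show that a plane net has few vertices with large angles. We apply this idea, with real weights, to two-dimensional projections of a net in a small ball. The outcome is a polynomial bound for the sum, over all vertices, of the angles between the lines meeting there. (Serre \cite{S} proved an estimate of a similar nature for hard balls.) A random partition of the space of directions then cuts the net into polynomially many bundles.

\subsection{Examples}
Suppose that a plane net crosses a segment $q$ times. We add three paths very close to the segment. The middle one zigzags between the outer two, and touches them only on the $q$ old edges. These edges bend slightly and absorb the force along the segment, which would otherwise obstruct the balance. The new net has six more ends and crosses the segment $2q+1$ times. Exponential examples are also known for hard balls \cite{BI}, but their construction is different.

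\subsection{Plan of the rest of the paper}
Section \ref{s:dual} contains the estimate for the angles. In section \ref{s:subdiv} we subdivide a net in a small ball into bundles. In section \ref{s:proofs} we deduce Theorems \ref{t:eucl} and \ref{t:riem} and their corollaries from Proposition~\ref{p:bundle}, which bounds the number of collisions in a bundle. This proposition is proved in section \ref{s:bundle}. Theorems \ref{t:plane} and \ref{t:torus} are proved in section \ref{s:examples}.

\section{Dual complexes and angles at the vertices}\label{s:dual}

\subsection{Conventions and the first variation}
In sections \ref{s:dual}, \ref{s:subdiv} and \ref{s:bundle}, $M$ is a complete manifold of dimension $n\ge2$ with sectional curvature in $[-1,1]$ and $\inj(M)\ge2$. This includes $M=\R^n$. We write $B(a,h)$ for a closed metric ball; it is convex if $h<1$.

For $o\in M$ let $r=\dist(o,\cdot)$, and let $\omega(x)\in T_oM$ be the unit vector pointing to $x$. Let $Y^\perp$ be the component of a tangent vector $Y$ orthogonal to $\nabla r$. The Hessian and Rauch comparison theorems \cite{P} give, for $0<r\le1$,
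\begin{equation}\label{e:comp}
\frac{3}{5r}|Y^\perp|^2\le\Hess r(Y,Y)\le\frac2r|Y^\perp|^2,\qquad
\frac r2|d\omega(Y)|\le|Y^\perp|\le2r|d\omega(Y)|.
\end{equation}

A \emph{time function} on a ball is a smooth function $t$ with $|\nabla t|=1$ and $\|\Hess t\|\le5$. For a unit vector $\xi\in T_aM$, the function
\[
t_\xi=\dist(\exp_a(-\xi/2),\,\cdot\,)
\]
is a time function on $B(a,1/10)$, and $\nabla t_\xi(a)=\xi$.

If $T$ denotes a unit tangent vector of a net $\Gamma$ and $Z$ is a vector field, then integration along the edges gives
\begin{equation}\label{e:var}
\int_\Gamma\langle\nabla_TZ,T\rangle=-\sum_v\langle I(v),Z(v)\rangle .
\end{equation}

\begin{lemma}\label{l:basic}
Let $\Gamma\subset B(a,\delta)$, $\delta\le1/10$, have boundary weight at most $N$. Then $\length(\Gamma)\le2\delta N$, and all vertices have degree at most $N$.
\end{lemma}

\begin{proof}
Apply \eqref{e:var} to $Z=r\nabla r$, where $r=\dist(a,\cdot)$. The integrand is at least $1/2$ by \eqref{e:comp}, and $|Z|\le\delta$. This proves the first claim. For a balanced vertex $v$, apply \eqref{e:var} to $Z=\nabla\dist(v,\cdot)$ on the part of $\Gamma$ outside a tiny ball around $v$. The left side is nonnegative and the right side is at most $N-\deg v$. For unbalanced vertices the claim is trivial.
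\end{proof}

\subsection{Graphs in the plane with real weights}
The following lemma is a version, for real weights, of the area estimate for the dual complex in \cite{FGKN}. The proof uses the classical stress function of Maxwell.

\begin{lemma}\label{l:dual}
Let $F$ map the vertices of a finite graph to $\R^2$, and let $c_e\ge0$ be numbers assigned to its edges. For an edge $e=vv'$ put $f_{ev}=c_e(F(v')-F(v))$. Let $b_v=\sum_{e\ni v}f_{ev}$ and $P=\sum_v|b_v|$. Then
\[
\sum_v\ \max_{e,e'\ni v}|f_{ev}\wedge f_{e'v}|\le P^2/2.
\]
\end{lemma}

\begin{proof}
Both sides are continuous in $F$, so we may assume that $F$ is injective. Draw each edge as a segment with tension $|f_{ev}|$. If $b_v\ne0$, draw from $F(v)$ a ray in the direction $-b_v$ with tension $|b_v|$. Make the crossings into vertices, and add the tensions on overlaps. The resulting system is in equilibrium at every vertex.

We can therefore assign a vector $g(\Omega)$ to each complementary region $\Omega$ so that, when we cross a segment or a ray, $g$ increases by its tension times its unit normal in the direction of crossing. Indeed, equilibrium says that the increments around each vertex add up to zero. As the jumps are normal and positive, $g$ is the gradient of a convex piecewise affine function $\varphi$.

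The subdifferential $\partial\varphi(F(v))$ is a convex polygon. For each $e\ni v$ it contains a segment of length $|f_{ev}|$ perpendicular to $f_{ev}$. So its area is at least $\frac12|f_{ev}\wedge f_{e'v}|$ for all $e,e'\ni v$. Subdifferentials at distinct points have disjoint interiors.

The slope of $\varphi$ is nondecreasing along every line. Hence all subdifferentials lie in the convex hull of the vectors $g(\Omega)$ with $\Omega$ unbounded. Going around a large circle, we see that these vectors lie on a closed broken line of length $P$. Their convex hull has diameter at most $P/2$, and so its area is at most $P^2/4$.
\end{proof}

\subsection{Nets in small balls}\label{s:small}
Let $N$ be a positive integer, and let $\Gamma$ be a net of boundary weight at most $N$ in $B(a,\delta)$, where
\begin{equation}\label{e:delta}
\delta=10^{-5}(nN)^{-1/2}.
\end{equation}
Subdivide the edges so that each has (unweighted) length $\ell_e\le\delta$. Identify $T_aM$ with $\R^n$ by an orthonormal basis $\xi_1,\dots,\xi_n$, and put $X=(t_{\xi_1},\dots,t_{\xi_n})$. For an edge $e=vv'$ define its \emph{chord vector}
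\[
u_{ev}=\frac{X(v')-X(v)}{\ell_e}\in\R^n .
\]
Let $T$ be the unit tangent vector at any point of $e$, directed from $v$ to $v'$. Since $\|\Hess t_\xi\|\le5$, each coordinate of $u_{ev}-dX(T)$ is at most $5\ell_e$ in absolute value. Let a bar denote parallel transport to $a$ along the radial geodesic. The same Hessian bound gives $|\overline{\nabla t_\xi}-\xi|\le5\delta$, and so $|dX(T)-\overline T|\le5\sqrt n\,\delta$. Consequently
\begin{equation}\label{e:chord}
|u_{ev}-\overline T|\le10\sqrt n\,\delta,\qquad |u_{ev}|\ge0.9,\qquad
\Bigl|\frac{u_{ev}}{|u_{ev}|}-\overline T\Bigr|\le20\sqrt n\,\delta .
\end{equation}

\begin{lemma}\label{l:angles}
Put $\theta(v)=\max_{e,e'\ni v}|u_{ev}\wedge u_{e'v}|$. Then $\sum_v\theta(v)\le n^2N^2$.
\end{lemma}

\begin{proof}
Let $F$ be a pair of coordinates of $X$, and apply Lemma~\ref{l:dual} with $c_e=w(e)/\ell_e$. We have $|f_{ev}-w(e)\,dF(T_{ev})|\le5\sqrt2\,w(e)\ell_e$. By Lemma~\ref{l:basic},
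\[
P\le\sum_v|dF(I(v))|+10\sqrt2\length(\Gamma)\le\sqrt2\,N(1+20\delta)\le2N.
\]
As $w\ge1$, the sum over $v$ of the largest absolute value of the corresponding coordinate of $u_{ev}\wedge u_{e'v}$ is at most $2N^2$. There are fewer than $n^2/2$ pairs of coordinates.
\end{proof}

\section{Subdividing a net into bundles}\label{s:subdiv}

\begin{definition}\label{d:bundle}
Let $t$ be a time function on $B(a,\eta)$, and let $J$ be a compact interval. A \emph{$k$-bundle} consists of $k$ piecewise geodesic curves $\gamma_i\colon J\to B(a,\eta)$, called \emph{strands}, with the following properties.
\begin{enumerate}
\item $t(\gamma_i(s))=s$, and the one-sided unit tangent vectors $T_i(s\pm)$ of $\gamma_i$ satisfy $|T_i-\nabla t|\le\eta$.
\item For each interior point $s$ of $J$ and each $x\in M$,
\[
\sum_{i:\,\gamma_i(s)=x}T_i(s-)=\sum_{i:\,\gamma_i(s)=x}T_i(s+).
\]
\end{enumerate}
A point $x$ is a \emph{collision}, at the time $s=t(x)$ interior to $J$, if the vectors $T_i(s\pm)$ with $\gamma_i(s)=x$ are not all equal.
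\end{definition}

Different strands are allowed to share segments. The following bound is proved in section~\ref{s:bundle}.

\begin{proposition}\label{p:bundle}
If $\eta\sqrt k\le1/500$, then a $k$-bundle has at most $10^{12k}$ collisions.
\end{proposition}

It implies the local version of our upper bounds.

\begin{proposition}\label{p:local}
A net $\Gamma\subset B(a,\delta)$ of boundary weight at most $N$, with $\delta$ as in \eqref{e:delta}, has at most $n^5\,10^{14N}$ branch points.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:basic} we may assume that $N\ge3$. We use the notation of section \ref{s:small}, and put $\lambda=10^{-3}N^{-1/2}$ and $\eta=2\lambda$.

\smallskip\noindent
{\bf Step 1: sorting the edges.} Let $\Pi_e\in\R^{n\times n}$ be the orthogonal projection onto the line spanned by the chord vector of $e$. If two such lines make an angle $\beta\le\pi/2$, then the Euclidean distance between the projections is $\sqrt2\sin\beta$. By \eqref{e:chord}, $|\Pi_e-\Pi_{e'}|\le2\theta(v)$ for $e,e'\ni v$.

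Partition $\R^{n\times n}$ by a randomly translated grid of cubes of side $\lambda/n$, and hence of diameter $\lambda$. Call $v$ \emph{mixed} if the points $\Pi_e$, $e\ni v$, do not all lie in one cube. This has probability at most $n^2\cdot2\theta(v)\cdot n/\lambda$. By Lemma~\ref{l:angles} we can fix a grid with at most $2n^5N^2/\lambda$ mixed vertices. Call a vertex \emph{marked} if it is mixed or unbalanced. The number of marked vertices is
\[
\mu\le2001\,n^5N^{5/2}.
\]

For a cube $Q$ let $\Gamma_Q$ be the union of the edges with $\Pi_e\in Q$. If it is nonempty, choose a unit vector $\xi$ parallel to the chord vector of one of its edges, and put $t=t_\xi$. Orient each edge of $\Gamma_Q$ so that its chord vector $u$ satisfies $\langle u,\xi\rangle\ge0$. Then $|u/|u|-\xi|=2\sin(\beta/2)\le\sqrt2\sin\beta\le\lambda$, where $\beta$ is the angle between $u$ and $\xi$. By \eqref{e:chord}, the oriented unit tangent vectors of $\Gamma_Q$ satisfy
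\[
|T-\nabla t|\le20\sqrt n\,\delta+\lambda+5\delta\le\eta,\qquad\text{so}\qquad
1-\eta^2/2\le\langle T,\nabla t\rangle\le1 .
\]

\smallskip\noindent
{\bf Step 2: forming bundles.} Let $v$ be an unmarked vertex of $\Gamma_Q$. All edges of $\Gamma$ at $v$ belong to $\Gamma_Q$. Take the inner product of $I(v)=0$ with $\nabla t$. We see that the total weights of the incoming and of the outgoing edges differ by at most $N\eta^2/2<1$. Being integers, they are equal (compare \cite[Section 3]{B}).

Call the values of $t$ at the marked vertices of $\Gamma_Q$ the \emph{levels} of $Q$. They include the minimum and the maximum of $t$ on $\Gamma_Q$. Let $J$ be the interval between two consecutive levels. Take $w(e)$ copies of each edge $e$ of $\Gamma_Q\cap t^{-1}(J)$, and match incoming copies with outgoing ones at every vertex over the interior of $J$. This yields a $k$-bundle for some $k\ge0$. Every branch point of $\Gamma$ that lies in $\Gamma_Q$ over the interior of $J$ is a collision of this bundle.

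We claim that $k\le N$. Let $\psi$ be a smooth nondecreasing function going from $-1/2$ to $1/2$, with $\psi'$ supported in $J$. Apply \eqref{e:var} on all of $\Gamma$ to $Z=\psi(t)\nabla t$. We get
\[
k(1-\eta^2/2)\le\int_\Gamma\psi'(t)\langle T,\nabla t\rangle^2\le\frac N2+\frac52\length(\Gamma)\le\frac N2+5\delta N,
\]
which proves the claim. So Proposition~\ref{p:bundle} applies to the bundle.

\smallskip\noindent
{\bf Step 3: counting.} An unmarked vertex of $\Gamma_Q$ lying exactly on a level is the initial point of a strand of the next bundle. Hence each level contains at most $N$ such vertices. A marked vertex belongs to at most $N$ of the graphs $\Gamma_Q$, so all the cubes together have at most $N\mu$ levels. The number of branch points is therefore at most
\[
\mu+N\mu\,(N+10^{12N})\le6003\,n^5N^{7/2}\,10^{12N}\le n^5\,10^{14N}.\qedhere
\]
\end{proof}

\section{Proofs of Theorems 1 and 2 modulo Proposition 1}\label{s:proofs}

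\subsection{Geodesic nets in Euclidean spaces}

\begin{proof}[Proof of Theorem \ref{t:eucl}]
We may assume that $N$ is an integer and that the net has a branch point. An extreme point of the convex hull of the net is an unbalanced vertex. So the net lies in an affine subspace of dimension less than $N$, and we may assume that $2\le n\le N$. Rescale the net so that it fits in a ball of radius $\delta$. Proposition~\ref{p:local} gives the bound $N^5\,10^{14N}\le10^{15N}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:imb}]
We extend the net as in \cite{NP,FGKN}. For $n\ge2$ and an unbalanced vertex $v$, the vector $-I(v)$ is a sum of $\max\{2,\lceil|I(v)|\rceil\}\le|I(v)|+2$ unit vectors. Attach rays at $v$ in these directions, and cut them at a large sphere enclosing the net. Insert vertices at the intersections, and add the weights on overlaps. The new net has boundary weight at most $I+2U$, and all old branch points remain branch points.
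\end{proof}

\subsection{Geodesic nets in closed manifolds}

\begin{proof}[Proof of Theorem \ref{t:riem}]
Multiply all distances by $2/\rho$. Then $M$ satisfies the conventions of section \ref{s:dual}, and the net $\Gamma$ has length $L=2l/\rho$. Let $S$ be the set of branch points at distance at least $2$ from all unbalanced vertices. We may assume that $S\neq\emptyset$.

Fix $x\in S$, and put $r=\dist(x,\cdot)$ and $m(h)=\length(\Gamma\cap B(x,h))$. For almost all $h\in(0,1)$ the sphere $r=h$ avoids the vertices and is transverse to the edges. Then $\Gamma\cap B(x,h)$ is a net; let $N(h)$ be its boundary weight. Let $\phi(h)\le N(h)$ be the sum of $w|\langle T,\nabla r\rangle|$ over the points of $\Gamma$ on this sphere.

Formula \eqref{e:var} for $Z=\nabla r$ on annuli shows that $\phi$ is nondecreasing; also $\phi(0+)=\deg x\ge2$. The coarea inequality and \eqref{e:var} for $Z=r\nabla r$ give
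\[
\int_0^h\phi\le\int_0^hN\le m(h)\le2h\,\phi(h).
\]
It follows that $m(h)\ge2h$, and so $L\ge2$. Next, $\int_{1/2}^1\phi\le L$ gives $\phi\le2L$ on $(0,1/2)$. Hence $m(h)\le4hL$ there.

Put $N=\lfloor8L\rfloor\ge16$, and define $\delta$ by \eqref{e:delta}. The average of $N(h)$ over $(\delta/2,\delta)$ is at most $8L$, so $N(h)\le N$ for some $h$ in this interval. By Proposition~\ref{p:local}, the ball $B(x,\delta/2)$ contains at most $n^5\,10^{14N}$ branch points.

Choose a maximal subset of $S$ with pairwise distances greater than $\delta/2$. The balls of radius $\delta/2$ around its points cover $S$. The balls of radius $\delta/4$ are disjoint, and each contains length at least $\delta/2$. So the subset has at most $2L/\delta\le\sqrt n\,10^N$ points. Thus $|S|\le n^6\,10^{15N}\le n^6\,10^{120L}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:surf}]
Let $\ell$ be the length of a shortest periodic geodesic. Klingenberg's lemma \cite{P} gives $\inj(M)\ge\min\{\pi,\ell/2\}$. The Heintze--Karcher inequality \cite{HK} gives $v\le2\ell\sinh d\le\ell e^d$. So $1/\rho\le\max\{1,2e^d/v\}$.
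\end{proof}

\section{Bounding the number of collisions in a bundle}\label{s:bundle}

\subsection{Proof of Proposition 1 modulo lemmata 4 and 5}\label{s:modulo}
Consider a $k$-bundle with $\eta\sqrt k\le1/500$. The length of $J$ is at most $2\eta$, and $1\le|\gamma_i'|\le1.1$. Replacing $t$ by $-t$ and reversing the strands gives another bundle, the \emph{reversed} one.

Let $d_{ij}(s)=\dist(\gamma_i(s),\gamma_j(s))$, and let $P_{ij}$ be the parallel transport from $\gamma_j(s)$ to $\gamma_i(s)$ along the shortest geodesic. We measure the spread of the positions and of the directions by
\[
\Lambda(s)^2=\frac1k\sum_{i,j}d_{ij}(s)^2,\qquad
V(s\pm)^2=\frac1k\sum_{i,j}|T_i(s\pm)-P_{ij}T_j(s\pm)|^2 .
\]
Since $d_{ij}\le2\eta$ and $\|\Hess t\|\le5$, we have $\Lambda\le2\sqrt k\,\eta$ and $V\le12\sqrt k\,\eta$. For curves $\omega_1,\dots,\omega_k$ in $\R^n$ we similarly put
\[
\Theta(s)^2=\frac1k\sum_{i,j}|\omega_i(s)-\omega_j(s)|^2 .
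\]
Continuous piecewise smooth curves $\omega_i$, defined on a subinterval of $J$, form a \emph{picture} of the bundle if $\gamma_i(s)=\gamma_j(s)$ implies $\omega_i(s)=\omega_j(s)$.

For $o\in B(a,1/2)$ and $r=\dist(o,\cdot)$ define
\[
E(s)^2=\sum_i|T_i-\nabla r|^2=2k-2\sum_i\langle T_i,\nabla r(\gamma_i(s))\rangle .
\]
Suppose that no strand passes through $o$ during some time interval. By Definition~\ref{d:bundle}(2), $E$ has no jumps there. Away from the break points,
\begin{equation}\label{e:mono}
(E^2)'=-2\sum_i|\gamma_i'|\Hess r(T_i,T_i)\le0 .
\end{equation}

\begin{lemma}\label{l:view}
Let $s_0\in J$, $s_0<\max J$, and $0<\tau\le1/4$. Suppose that
\[
V(s_0+)+\Lambda(s_0)/\tau\le W\le1/20 .
\]
Put $R=R(s)=\tau+s-s_0$. Then the bundle has a picture on $[s_0,\max J]$ such that
\begin{itemize}
\item[(a)] $|\omega_i'|\le20\,W\tau^{1/2}R^{-3/2}$ for all $i$;
\item[(b)] $\Lambda\le7R\,\Theta$.
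\end{itemize}
Moreover, for $s>s_0$ the one-sided values of $V$ satisfy
\begin{itemize}
\item[(c)] $V(s\pm)\le8W(\tau/R)^{1/2}+8\Lambda(s)/R$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{l:count}
Let $k\ge2$ and $A\ge3$. Suppose that for all $k'<k$ every $k'$-bundle with the same $\eta$ has at most $A^{k'}$ collisions. Let a $k$-bundle have a picture on a compact interval $J_0\subset J$ such that $\Theta\ge1$ and $|\omega_i'|\le f$ for all $i$, where $f$ is continuous. Then at most
\[
400\Bigl(1+\int_{J_0}f\Bigr)A^{k-1}
\]
collisions occur at times in $J_0$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:bundle}]
We use induction on $k$, with $A=10^{12}$. A $1$-bundle has no collisions, so let $k\ge2$. Let $\Lambda$ attain its minimum $\Lambda_*$ on $J$ at $s_*$.

Suppose first that $\Lambda_*=0$, so that all strands pass through one point $o$ at time $s_*$. For this $o$ we have $E=0$ just after $s_*$. By \eqref{e:mono}, $E=0$ at all later times. Then $T_i=\nabla r$ for all $i$, and there are no collisions after $s_*$. The same holds before $s_*$, so there is at most one collision.

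Now let $\Lambda_*>0$. Assuming that $s_*<\max J$, we count the collisions at times $s\ge s_*$. Put
\[
V_*=V(s_*+),\qquad \tau=\min\{1/4,\ \Lambda_*/V_*\},\qquad W=2\Lambda_*/\tau=2\max\{V_*,4\Lambda_*\},
\]
where $\tau=1/4$ if $V_*=0$. Then $V_*+\Lambda_*/\tau\le W\le24\sqrt k\,\eta\le1/20$. Take the picture given by Lemma~\ref{l:view} with $s_0=s_*$. We claim that
\begin{equation}\label{e:spread}
\Theta(s)\ge\frac{W}{14\cdot10^6}\qquad\text{for all }s\ge s_* .
\end{equation}

If $R(s)\le10^6\tau$, then (b) gives $\Theta\ge\Lambda_*/(7R)=W\tau/(14R)$, and \eqref{e:spread} holds.

Let $R=R(s)>10^6\tau$. As $R\le\tau+2\eta$, this forces $\tau<1/4$ and $R\le4\eta$. In particular $V_*=W/2$. Suppose that $\Theta(s)\le10^{-4}W$. Then (b) and (c) give
\[
V(s-)+\Lambda(s)/R\le8\cdot10^{-3}W+63\,\Theta(s)\le W/50 .
\]
So Lemma~\ref{l:view} applies to the reversed bundle, starting at the moment $s$, with $R$ in place of $\tau$ and $W/50$ in place of $W$. Its part (c), at the moment $s_*$, gives
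\[
\frac W2=V_*\le\frac{8W}{50}+\frac{8\Lambda_*}R\le\Bigl(\frac8{50}+\frac4{10^6}\Bigr)W .
\]
This is impossible, and \eqref{e:spread} is proved.

Multiply the curves $\omega_i$ by $14\cdot10^6/W$. Then $\Theta\ge1$, and by (a) their speeds are at most $f=28\cdot10^7\,\tau^{1/2}R^{-3/2}$. The integral of $f$ is at most $56\cdot10^7$. By Lemma~\ref{l:count}, at most $400(1+56\cdot10^7)A^{k-1}<A^k/2$ collisions occur at times $s\ge s_*$. The reversed bundle gives the same bound for $s\le s_*$.
\end{proof}

\subsection{Proof of Lemma 4: the view from behind the bundle}
By the triangle inequality in $\ell^2$ and averaging over $j$, there is an index $j$ such that, at time $s_0+$,
\[
\sum_i\bigl(|T_i-P_{ij}T_j|+d_{ij}/\tau\bigr)^2\le W^2 .
\]
Put $o=\exp_{\gamma_j(s_0)}(-\tau T_j(s_0+))$, so that $\nabla r=T_j(s_0+)$ at $\gamma_j(s_0)$. We have $d_{ij}\le\tau/20$. So $\tau/2\le r\le1.1\tau$ on the geodesic from $\gamma_j(s_0)$ to $\gamma_i(s_0)$, and $\|\Hess r\|\le4/\tau$ there. Hence $|T_i-\nabla r|\le|T_i-P_{ij}T_j|+4d_{ij}/\tau$, and
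\[
E(s_0+)\le4W\le1/5 .
\]

Let $r_i=r(\gamma_i(s))$, and let $\alpha_i$ be the angle between $T_i$ and $\nabla r$. As long as the strands avoid $o$, \eqref{e:mono} gives $E\le1/5$. Then $\cos\alpha_i\ge0.98$ and $1/2\le r_i'\le1.1$. So the strands move away from $o$ and never reach it, and
\[
R/2\le r_i\le1.1R .
\]
Also $\sin^2\alpha_i=\frac12(1+\cos\alpha_i)|T_i-\nabla r|^2\ge0.99\,|T_i-\nabla r|^2$. Now \eqref{e:comp} and \eqref{e:mono} give
\[
(E^2)'\le-\frac65\cdot\frac{0.99}{1.1R}\,E^2\le-\frac{E^2}R,\qquad\text{and so}\qquad E\le4W(\tau/R)^{1/2}.
\]

The required picture is $\omega_i(s)=\omega(\gamma_i(s))\in T_oM$, where $\omega$ is the direction seen from $o$.

(a) By \eqref{e:comp}, $|\omega_i'|\le2|\gamma_i'|\sin\alpha_i/r_i\le5E/R$.

(b) Take any two points $x=\gamma_i(s)\ne y=\gamma_j(s)$. Let $\nu$ be the initial unit vector of the shortest geodesic from $x$ to $y$. Since $t(x)=t(y)$ and $\|\Hess t\|\le5$, we have $|\langle\nu,\nabla t\rangle|\le5d_{ij}/2\le5\eta$. At $x$ we also have $|\nabla r-\nabla t|\le1/5+\eta$. As $r$ is convex,
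\[
r_j-r_i\ge d_{ij}\langle\nu,\nabla r\rangle\ge-d_{ij}/2 .
\]
By symmetry, $|r_i-r_j|\le d_{ij}/2$. Join $x$ to $y$ by moving first along the sphere $r=r_i$ and then radially. By \eqref{e:comp},
\[
d_{ij}\le2r_i\cdot\frac\pi2|\omega_i-\omega_j|+\frac{d_{ij}}2 .
\]
Thus $d_{ij}\le2.2\pi R\,|\omega_i-\omega_j|\le7R\,|\omega_i-\omega_j|$.

(c) For all $i,j$ we have $|\nabla r(\gamma_i)-P_{ij}\nabla r(\gamma_j)|\le8d_{ij}/R$. This is trivial if $d_{ij}\ge R/4$. Otherwise $r\ge R/4$ on the connecting geodesic, and it follows from \eqref{e:comp}. Hence
\[
|T_i-P_{ij}T_j|\le|T_i-\nabla r|+|T_j-\nabla r|+8d_{ij}/R ,
\]
and therefore $V\le2E+8\Lambda/R$. \qed

\subsection{Proof of Lemma 5: splitting into clusters}
Given $y_1,\dots,y_k\in\R^n$ and $\varepsilon>0$, join two indices if the corresponding points are at distance at most $\varepsilon$. The connected components of this graph are called \emph{$\varepsilon$-clusters}. Put $\varepsilon_j=2^{-j}/50$.

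\begin{lemma}\label{l:cluster}
If $k\ge2$ and $\frac1k\sum_{i,i'}|y_i-y_{i'}|^2\ge1$, then for some $j$ with $1\le j\le k-1$ all $\varepsilon_j$-clusters have at most $k-j$ elements.
\end{lemma}

\begin{proof}
Suppose not, and let $m=\lceil k/2\rceil\le k-1$. For each $j\le m$ there is an $\varepsilon_j$-cluster $K_j$ with at least $k-j+1>k/2$ elements. These clusters are nested, $K_1\supset\dots\supset K_m$, and $K_1$ contains all indices.

For $j<m$, at most $j$ indices lie outside $K_{j+1}$. So every point of $K_j$ is within distance $j\varepsilon_j$ of $K_{j+1}$. The diameter of $K_m$ is at most $k\varepsilon_m$.

Fix a point $z$ of $K_m$. Move each $y_i$ successively into $K_2,\dots,K_m$, and then to $z$. The step into $K_{j+1}$ is needed for at most $j$ of the points. Therefore
\[
\sum_i|y_i-z|\le\sum_{j<m}j^2\varepsilon_j+k^2\varepsilon_m\le4\sum_{j\ge1}j^2\varepsilon_j=\frac{24}{50}.
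\]
But then $\frac1k\sum_{i,i'}|y_i-y_{i'}|^2\le4\sum_i|y_i-z|^2<1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:count}]
We cover $J_0$ by consecutive intervals $[s,s']$, starting from its left end. Given $s$, choose $j$ by Lemma~\ref{l:cluster} for the points $\omega_i(s)$. Choose $s'$ so that $\int_s^{s'}f=\varepsilon_j/2$; if there is no such $s'$, take $s'=\max J_0$. Since $j<k$, the process ends. The sum of the numbers $\varepsilon_j/2$ over all the intervals is at most $1+\int_{J_0}f$.

At time $s$, points of different $\varepsilon_j$-clusters are more than $\varepsilon_j$ apart. During $[s,s']$ each of them moves by at most $\varepsilon_j/2$. So strands from different clusters do not meet during $[s,s']$, nor, by continuity, during a neighborhood of $[s,s']$ in $J$. Over a compact such neighborhood each cluster is a bundle, and each collision at a time in $[s,s']$ is a collision of one of these bundles.

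Let $k_1,k_2,\dots\le k-j$ be the sizes of the clusters. The function $A^x/x$ increases for $x\ge1$, and $k\le(j+1)(k-j)$. So the number of these collisions is at most
\[
\sum_iA^{k_i}\le\frac k{k-j}A^{k-j}\le(j+1)A^{k-j}
=100(j+1)\Bigl(\frac2A\Bigr)^jA^k\cdot\frac{\varepsilon_j}2\le400A^{k-1}\cdot\frac{\varepsilon_j}2 .
\]
The last step uses that $(j+1)(2/A)^j$ is nonincreasing in $j\ge1$ when $A\ge3$. Summing over the intervals completes the proof.
\end{proof}

\section{Geodesic nets with exponentially many branch points}\label{s:examples}

\subsection{The linearized zigzag}

\begin{lemma}\label{l:zigzag}
Let $q\ge0$ and $0=x_0<x_1<\dots<x_{q+1}=1$. There are continuous piecewise affine functions $y_+,y_0,y_-$ on $[0,1]$ with the following properties.
\begin{itemize}
\item[(a)] $y_+>0>y_-$, and $y_0(x_i)$ has the sign $(-1)^{i+1}$ for $0\le i\le q+1$. The three functions have distinct values at $0$, and also at $1$.
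\item[(b)] Their break points are among $x_1,\dots,x_q$. Let $1\le i\le q$. If $i$ is odd, then $y_0(x_i)=y_+(x_i)$ and $y_-$ has no break at $x_i$. If $i$ is even, then $y_0(x_i)=y_-(x_i)$ and $y_+$ has no break at $x_i$.
\item[(c)] The sum $y_++y_0+y_-$ is affine.
\end{itemize}
\end{lemma}

\begin{proof}
We construct the functions from left to right, keeping $y_+$ nondecreasing and $y_-$ nonincreasing. The \emph{target} at $x_i$ is $y_+(x_i)$ for odd $i$ and $y_-(x_i)$ for even $i$, except that for $i=q+1$ it is half of this value. On $[x_0,x_1]$ put $y_\pm=\pm1$, and let $y_0$ go affinely from $-1/2$ to the target at $x_1$.

Suppose that the functions are defined up to $x_i$, where $i\le q$ is odd. Continue $y_-$ to $x_{i+1}$ without a break, and let $y_0$ go affinely to the target at $x_{i+1}$. The slope of $y_0$ changes at $x_i$ from positive to negative. Continue $y_+$ to $x_{i+1}$, increasing its slope by the amount that the slope of $y_0$ has lost. For even $i$ do the same with $y_+$ and $y_-$ interchanged and the signs reversed.
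\end{proof}

\subsection{Geodesic nets in the plane: proof of Theorem 3}
A \emph{configuration} is a finite graph drawn in the plane with straight edges of positive length, which may cross. Some of its vertices are \emph{fixed} and the others are \emph{free}. It is \emph{stationary} if at each free vertex the unit vectors along the edges add up to zero. Equivalently, it is a critical point of the total length as a function of the free vertices.

If the vertices move with velocities $\zeta_p$, then the unit vector from $p$ to $p'$ changes at the rate $(\zeta_{p'}-\zeta_p)^\perp/|pp'|$, where $\perp$ denotes the component normal to the edge $pp'$. So the Hessian of the length is
\begin{equation}\label{e:hess}
\sum_{\text{edges }pp'}\frac{|(\zeta_{p'}-\zeta_p)^\perp|^2}{|pp'|}.
\end{equation}
We call a stationary configuration \emph{nondegenerate} if this form is positive definite on the fields $\zeta$ that vanish at the fixed vertices.

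\begin{proposition}\label{p:example}
For all $m\ge0$ and $\kappa>0$ there is a nondegenerate stationary configuration with the following properties.
\begin{enumerate}
\item It is a union of $3m$ edge-disjoint paths. Each path is the graph of a function on $[0,1]$ whose values and slopes are less than $\kappa$ in absolute value. The fixed vertices are the $6m$ ends of the paths.
\item Distinct vertices lie at distinct points, no two edges share a segment, and no point lies on more than three paths.
\item No vertex lies on the $x$-axis. Exactly $2^m-1$ edges meet this axis, and they do so at distinct points.
\item There are $2^m-m-1$ free vertices, each of degree $6$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $m=0$ take the empty configuration. Suppose that $G$ has these properties for $m$. Let $e_1,\dots,e_q$, where $q=2^m-1$, be the edges that cross the axis, at points $z_i=(x_i,0)$ with $0<x_1<\dots<x_q<1$. Take the functions of Lemma~\ref{l:zigzag}.

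Make each $z_i$ a free vertex subdividing $e_i$. Add three paths along the axis from $(0,0)$ to $(1,0)$, each with its own two fixed ends. The path $P_0$ has all the $z_i$ as vertices, $P_+$ has those with odd $i$, and $P_-$ those with even $i$. The resulting configuration $G_0$ is stationary.

It is also nondegenerate. Indeed, let \eqref{e:hess} vanish on a field $\zeta$ that is zero at the fixed vertices. The two halves of $e_i$ are collinear, so the Hessian of $G$ vanishes on the restriction of $\zeta$. Hence $\zeta=0$ at the old vertices. Then $\zeta_{z_i}$ is parallel to $e_i$. The edges of $P_0$ show that $\zeta_{z_i}$ is also horizontal. So $\zeta=0$.

Now move the ends of $P_*$, for $*\in\{+,0,-\}$, to $(0,\varepsilon y_*(0))$ and $(1,\varepsilon y_*(1))$, and keep the old fixed vertices in place. By the implicit function theorem, $G_0$ extends to a smooth family $G_\varepsilon$ of nondegenerate stationary configurations. The velocity of this family at $\varepsilon=0$ is the unique solution of the linearized balancing equations with the given velocities of the ends.

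We claim that this solution $\zeta$ vanishes at the old vertices, and that $\zeta_{z_i}$ is the vector parallel to $e_i$ with vertical component $y_0(x_i)$. Under this field the old edges and the halves of the $e_i$ do not turn. By Lemma~\ref{l:zigzag}(b), the rightward unit vector of an edge of $P_*$ changes at the rate $(0,y_*')$. So the linearized imbalance at $z_i$ is vertical and equals the jump of the slope of $y_++y_0+y_-$ at $x_i$. This is zero by Lemma~\ref{l:zigzag}(c), which proves the claim.

Thus, in $G_\varepsilon$, the vertex of $P_*$ that started at $(x_i,0)$ has abscissa $x_i+O(\varepsilon)$ and height $\varepsilon y_*(x_i)+O(\varepsilon^2)$. Let us check that for small $\varepsilon>0$ the configuration $G_\varepsilon$ has properties (1)--(4) for $m+1$.

Property (1) is clear. Property (4) holds because $(2^m-m-1)+q=2^{m+1}-m-2$. For (3), note that $P_+$ lies above the axis and $P_-$ lies below it. Each of the $q+1$ edges of $P_0$ crosses the axis near the zero of $y_0$ in the corresponding interval $(x_i,x_{i+1})$. Exactly one half of each $e_i$ crosses the axis, and it does so near $x_i$. This gives $2q+1=2^{m+1}-1$ distinct crossings, and there are no others.

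It remains to check (2). The vertices are distinct by Lemma~\ref{l:zigzag}(a) and property (3) of $G$. For the old paths alone, (2) is stable under small displacements of the vertices. A new edge cannot share a segment with an old one, because it tends to a segment of the axis, and no edge of $G$ lies on the axis. On each $[x_i,x_{i+1}]$ the affine function $y_0$ changes sign, so it differs from $y_+$ and from $y_-$. Hence $P_0$ shares no segment with $P_+$ or $P_-$. Finally, a point close to the axis lies on at most one old path, by (3). It lies on at most two new paths, since $P_+$ and $P_-$ are disjoint.
\end{proof}

Make all crossings in this configuration into vertices; they are balanced. By (1), (2) and (4) we obtain the net described in Theorem~\ref{t:plane}. \qed

\subsection{Closed nets on a torus: proof of Theorem 4}
Tile the plane by regular hexagons of side $3$, with one edge going from $(-1,0)$ to $(2,0)$. Divide by the lattice of translations that preserve the tiling. We get a flat torus $(T^2,g_0)$ with a closed net $H$ of length $9$. It has two vertices, one horizontal edge and two slanted edges.

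For $i\ge1$ let $H_i$ be the translate of $H$ by $(2^{-i},0)$. Its horizontal edge contains $[0,1]\times\{0\}$. Around the midpoint of each slanted edge of $H_i$ take the closed disc of radius $2^{-i-4}$. These discs are pairwise disjoint, and each meets exactly one edge among those of $H_1,H_2,\dots$. They accumulate only at the midpoints of the slanted edges of $H$, which lie on no $H_i$. We will change the metric only inside the discs.

Choose disjoint sets of indices $I_1,I_2,\dots$ with $|I_m|=3m$. Fix $m$, take the configuration of Proposition~\ref{p:example} with a small $\kappa$, and label its paths by $I_m$. Prolong the two end edges of the path labelled $i$ up to the lines $x=-1+2^{-i}$ and $x=2+2^{-i}$. At each of the two new ends attach two segments so that all angles there are $120^\circ$. As $\kappa\to0$, these four segments can be taken to converge to the halves of the slanted edges of $H_i$.

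Inside the disc $D$ of each such slanted edge, join the two corresponding segments by a smooth curve. In coordinates $(x,y)$ in which the edge lies on the $x$-axis, we can take this curve to be a graph $y=h(x)$, where $h\to0$ in $C^\infty$ as $\kappa\to0$. We also arrange that its signed curvature $c(x)$ is supported over a fixed short interval around the center of $D$. Put
\[
\varphi_D(x,y)=\chi(y)\,c(x)\,\frac{y-h(x)}{\sqrt{1+h'(x)^2}},
\]
where $\chi$ is a fixed cutoff function, equal to $1$ near $0$ and such that $\varphi_D$ is supported in the interior of $D$. For small $\kappa$ the normal derivative of $\varphi_D$ along the curve equals the curvature of the curve. So the curve is a geodesic of the metric $e^{2\varphi_D}g_0$. Also $\varphi_D\to0$ in $C^\infty$ as $\kappa\to0$.

Let $\Gamma_m$ be the resulting graph. It converges to $\bigcup_{i\in I_m}H_i$ as $\kappa\to0$, and this set has positive distance from the union of the discs with indices outside $I_m$. Choose $\kappa=\kappa_m$ so small that the following conditions hold.
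\begin{itemize}
\item The graph $\Gamma_m$ meets only its own $6m$ discs, and each of them only along the curve just constructed.
\item The $g_0$-length of $\Gamma_m$ is at most $28m$.
\item The sum of the $6m$ functions $\varphi_D$ has $C^m$-norm at most $2^{-m}\varepsilon_m$, where $\varepsilon_m\in(0,1/100)$ is prescribed.
\end{itemize}

Let $\varphi$ be the sum of all the functions $\varphi_D$, over all $m$. The metric $g=e^{2\varphi}g_0$ is smooth, and a suitable choice of the $\varepsilon_m$ puts it in any given $C^\infty$-neighborhood of $g_0$. Insert vertices at the crossings of $\Gamma_m$, and add the weights on overlaps, if there are any. Then $\Gamma_m$ is a closed geodesic net for $g$ of length at most $30m$. The $2^m-m-1$ free vertices of the configuration are among its branch points. \qed

\end{document}
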